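\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\Rea{\mathrm{Re}\,}
\def\End{\mathrm{End}\,}
\def\HH{\mathcal{H}}
\def\gg{\mathfrak{g}}
\def\hh{\mathfrak{h}}
\title{Circular polygons with finite monodromy and the finiteness problem
for minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
The Gauss map of a minimal disk bounded by a space polygon is a circular
polygon with slits, and the disks with given edge directions form a real
isomonodromic family. We prove that if the monodromy of this family is finite,
for example if all edges are parallel to the coordinate axes, then the polygon
bounds only finitely many minimal disks. We do not assume stability,
genericity, or absence of branch points. The same method shows that a flat
three-dimensional torus contains, up to translation, only finitely many
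embedded minimal surfaces of given genus and bounded area.
\end{abstract}

\noindent
{\bf 0. Introduction}
\vspace{.1in}

Let $w_1,w_2$ be independent solutions of a Fuchsian equation
\begin{equation}\label{ode}
w''-Pw'+Qw=0
\end{equation}
which are holomorphic in the upper half-plane $H$. Then
\begin{equation}\label{weier}
X=\Rea\int\left(w_1^2-w_2^2,\; i(w_1^2+w_2^2),\; 2w_1w_2\right)dz
\end{equation}
is a minimal surface, and $f=w_1/w_2$ is its Gauss map.
Riemann, Weierstrass and Schwarz approached the Plateau problem for a polygon
$\Gamma\subset\R^3$ in this way. The preimages of the vertices are real
singular points of (\ref{ode}), and all other singularities are apparent.
The function $f$ sends the preimage of each edge into the great circle
orthogonal to that edge. So the directions of the edges determine a chain of
circles, and with it the monodromy of (\ref{ode}). Changing the lengths of the
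edges produces a real isomonodromic deformation. This is the basis of
Garnier's solution of the Plateau problem \cite{Gar}, see Desideri \cite{Des}.
For a chain of four circles the deformation is governed by Painlev\'e VI.
Eremenko and Gabrielov \cite{EG} described it geometrically, as the motion
of a slit in a circular quadrilateral, and used this to count the special
points of real solutions.

There are two classical finiteness problems about these equations. In the
first, the singular points are given and the monodromy is required to be
unitary. This is the problem on spherical metrics with conic singularities
\cite{E}, and Tan \cite{Tan} recently proved that it has finitely many
solutions. In the second, the monodromy is given, and the singular points have
to be chosen so that the edges have prescribed lengths:
\vspace{.1in}

{\em Does a polygon bound only finitely many minimal disks?}
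\vspace{.1in}

This is the polygonal case of the finiteness problem for minimal surfaces,
see \cite{Nit,DHS}. The known results restrict the surfaces or the shape of the
contour, or assume that the contour is generic. Tomi \cite{Tomi} proved
finiteness of the set of disks of least area for an analytic contour.
Nitsche \cite{Nit} treated analytic contours of total curvature at most $6\pi$
which bound no branched disks. B\"ohme and Tromba \cite{BT} proved finiteness
for generic smooth contours. For polygons, Heinz \cite{Heinz} showed that the
disks correspond to critical points of an analytic function of finitely many
variables, and Jakob \cite{Jakob} proved that an extreme polygon bounds
finitely many immersed stable disks. The difficulty is to exclude a continuous
family of unstable disks.

We answer the question for every polygon with finite monodromy.
Let $\Gamma$ be a simple closed polygon in $\R^3$, and let $G(\Gamma)\subset
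SO(3)$ be the group generated by the rotations through $\pi$ about the
directions of its edges. A {\em minimal disk} bounded by $\Gamma$ is a
continuous map $X:\overline{H}\to\R^3$, where $\overline H$ is the closure of
$H$ in the Riemann sphere, which is harmonic and weakly conformal in $H$ and
maps $\partial H$ homeomorphically onto $\Gamma$. Branch points are allowed.
We identify disks which differ by a conformal or anti-conformal change of
the variable.
\vspace{.1in}

\noindent
{\bf Theorem 1.} {\em If $G(\Gamma)$ is finite, then $\Gamma$ bounds only
finitely many minimal disks.}
\vspace{.1in}

The assumption concerns only the directions of the edges. Their number and
lengths, and the knot type of $\Gamma$, are arbitrary. It holds when the
edges are parallel to the coordinate axes, or more generally to edges and face
diagonals of a cube. It also holds when each edge is vertical or horizontal and
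the angles between horizontal edges are rational multiples of $\pi$.
Theorem 1 falls short of the whole problem: the case of infinite $G(\Gamma)$
remains open, see section 6.

Schwarz obtained triply periodic surfaces from such polygons. For embedded
triply periodic surfaces we solve the finiteness problem with no
assumption of symmetry.
\vspace{.1in}

\noindent
{\bf Theorem 2.} {\em Let $T=\R^3/\Lambda$ be a flat torus, $g\geq 2$ and $A>0$.
Up to translation, $T$ contains only finitely many closed connected orientable
embedded minimal surfaces of genus $g$ and area at most $A$.}
\vspace{.1in}

In particular, such a surface has no minimal deformations in $T$ other than
translations. This is standard for surfaces whose Jacobi fields all come from
translations, but surfaces with additional Jacobi fields exist,
see \cite{KPS}. The bound on the area cannot be dropped, since every flat torus
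contains infinitely many embedded minimal surfaces of genus three \cite{Meeks}.

Both theorems are derived from a statement on periods. We write $a\cdot b$ for
the standard {\em bilinear} product in $\C^k$. A vector
$\omega=(\omega^1,\ldots,\omega^k)$ of holomorphic differentials on a Riemann
surface is called {\em null} if the quadratic differential $\omega\cdot\omega$
is zero. This means that $\Rea\int\omega$ is a minimal surface in $\R^k$.
\vspace{.1in}

\noindent
{\bf Theorem 3.} {\em Let $s\mapsto\Sigma_s$ be a real analytic arc in the
Teichm\"uller space of a closed surface $\Sigma$ of genus at least two. Fix
$c\in H^1(\Sigma,\R^k)$, and let $\omega(s)$ be the vector of holomorphic
differentials on $\Sigma_s$ whose real part has cohomology class $c$.
If $\omega(s)$ is null for all $s$, then the class of $\omega(s)$ in
$H^1(\Sigma,\C^k)$ does not depend on $s$.}
\vspace{.1in}

In other words, if a minimal surface is deformed with constant periods, then
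the periods of the conjugate surface are constant too.

To prove Theorem 3 we complexify the arc and take its Zariski closure. An
argument which goes back to Ax \cite{Ax} shows that this closure has a tangent
vector for every element of the monodromy Lie algebra. We use it in the form
found by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}; compare the
Ax--Schanuel theorem of Bakker and Tsimerman \cite{BaT}. By theorems of Deligne,
the derivative of the period map belongs to this algebra. The corresponding
tangent vector gives an identity which, by the Riemann bilinear relations,
forces the conjugate periods to be constant. The facts from Hodge theory that
we need are stated in the Appendix.
\vspace{.2in}

\noindent
{\bf 1. Zariski dense horizontal curves}
\vspace{.1in}

Let $U$ be a smooth irreducible quasi-projective variety, and $\HH$ an
algebraic vector bundle on $U$ with a flat algebraic connection $\nabla$.
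The {\em monodromy algebra} at $u\in U$ is the Lie algebra of the Zariski
closure of the monodromy group in $GL(\HH_u)$.

Suppose that we are given a vector space $E$ and isomorphisms
$e(u):\HH_u\to E$ which depend algebraically on $u$. Then
$$\Omega=(\nabla e)\,e^{-1}$$
is an algebraic $1$-form on $U$ with values in $\End E$.
We call a holomorphic map of a disk into $U$ {\em horizontal} if $\Omega$
vanishes on it. The following lemma is essentially contained in \cite{BCFN}.
We include a proof.
\vspace{.1in}

\noindent
{\bf Lemma 1.} {\em Suppose that there is a horizontal disk $\gamma$ whose
image is Zariski dense in $U$. Let $U'\subset U$ be the Zariski open set where
$\Omega$ has maximal rank. Let $u\in U'$, and let $\gg\subset\End E$ be the
monodromy algebra of $\HH|_{U'}$ at $u$, transported by $e(u)$. Then}
$$[\gg,\gg]\subset\Omega(T_uU).$$

{\em Proof.} By the identity theorem, the image of every open subset of the
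disk is Zariski dense. So we may assume that $\gamma$ lies in a small open
subset of $U'$ on which $\HH$ has a flat frame. In a flat frame $e$ is a matrix
function $\Phi$, and
$$\Omega=d\Phi\,\Phi^{-1}.$$
The rank of $\Phi$ is constant, so locally its image is a submanifold $N$ of
$GL(E)$, and
\begin{equation}\label{tang}
\Omega(T_xU)=(T_{\Phi(x)}N)\,\Phi(x)^{-1}.
\end{equation}
As $\Phi$ is constant on $\gamma$, so is the subspace (\ref{tang}). But
$x\mapsto\Omega(T_xU)$ is an algebraic map from $U'$ to a Grassmannian.
It is therefore constant on $U'$, and we denote its value by $\hh$.

By (\ref{tang}), $N$ is an integral manifold of the right invariant
distribution defined by $\hh$, and $\dim N=\dim\hh$. So $\hh$ is a Lie algebra.
Let $K$ be the corresponding connected Lie subgroup of $GL(E)$, which need not
be closed.

Now choose the flat frame near $u$ so that $\Phi(u)=I$, and continue it along
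a loop in $U'$. Since $d\Phi\,\Phi^{-1}$ takes values in $\hh$, the matrix
$\Phi$ stays in $K$. At the end of the loop it equals the monodromy matrix.
So $K$ contains the monodromy group, and $\gg$ is contained in the Lie algebra
$\hh_1$ of the Zariski closure of $K$. By a theorem of Chevalley
\cite[Corollary 7.9]{Borel}, $[\hh_1,\hh_1]=[\hh,\hh]$. Hence
$[\gg,\gg]\subset\hh$, which proves the lemma.
\vspace{.2in}

\noindent
{\bf 2. Deformations with constant periods. Proof of Theorem 3}
\vspace{.1in}

Put $V=H^1(\Sigma,\C^k)$, and
$$\langle\alpha,\beta\rangle=\sum_{j=1}^k\int_\Sigma\alpha^j\wedge\beta^j,
\quad\alpha,\beta\in V.$$
We identify holomorphic differentials with their cohomology classes. The
statement is local, so we work near $s=0$.
\vspace{.1in}

{\em Complexification.} The arc extends to a holomorphic family $\Sigma_s$
over a small disk centered at $0$. Let $\Sigma_s^*$ be the Riemann surface
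conjugate to $\Sigma_{\overline s}$. This is another holomorphic family, marked
by the same surface $\Sigma$ with the opposite orientation. For $s=0$, and hence
for all small $s$, we have
$$V=H^{1,0}(\Sigma_s)^k\oplus H^{1,0}(\Sigma^*_s)^k.$$
Decomposing $2c$ accordingly, we obtain
\begin{equation}\label{sum}
\omega(s)+\omega^*(s)=2c,
\end{equation}
where both terms are holomorphic in $s$. For real $s$, the first term is the
given $\omega(s)$, and the second is $\overline{\omega(s)}$. Both are null for
real $s$, and therefore for all $s$.
\vspace{.1in}

{\em The Zariski closure.} Let $\mathcal{M}$ be the moduli space of curves of
the genus of $\Sigma$ with a level $3$ structure. It is a smooth
quasi-projective variety which carries a universal curve. Consider the
quasi-projective variety of all collections
$$(C_1,C_2,\omega_1,\omega_2,e_1,e_2),$$
where $C_i\in\mathcal{M}$, $\omega_i$ is a vector of $k$ holomorphic
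differentials on $C_i$, and $e_i:H^1(C_i,\C^k)\to V$ is a linear isomorphism.
The algebraic structure is that of de Rham cohomology, see a) in the Appendix.
We choose level structures on our two families, and define a holomorphic disk
in this variety by
$$\gamma(s)=\left(\Sigma_s,\Sigma_s^*,\omega(s),\omega^*(s),e_1(s),e_2(s)\right),$$
where $e_1(s)$ and $e_2(s)$ are given by the markings.

The Zariski closure of the image of $\gamma$ is irreducible. Let $U$ be its
smooth part. Every non-empty Zariski open subset of $U$ contains $\gamma(s)$
for all $s$ outside a discrete set. The following algebraic conditions hold on
$\gamma$, and therefore everywhere on $U$:
\begin{equation}\label{null}
\omega_1\cdot\omega_1=0,\qquad\omega_2\cdot\omega_2=0,
\end{equation}
\begin{equation}\label{per}
e_1\omega_1+e_2\omega_2=2c,
\end{equation}
\begin{equation}\label{sympl}
\langle e_1\alpha,e_1\beta\rangle=\langle\alpha,\beta\rangle_{C_1},\qquad
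\langle e_2\alpha,e_2\beta\rangle=-\langle\alpha,\beta\rangle_{C_2}.
\end{equation}
Here $\langle\;,\;\rangle_{C_i}$ is the intersection form on $H^1(C_i,\C^k)$.

Let $\HH$ be the bundle on $U$ with fiber $H^1(C_1,\C^k)\oplus H^1(C_2,\C^k)$,
equipped with the Gauss--Manin connection. We take $E=V\oplus V$ and
$e=e_1\oplus e_2$. The markings are flat along $\gamma$, so $\gamma$ is
horizontal, and Lemma~1 applies.

Fix a {\em real} $s$ for which $u=\gamma(s)\in U'$. Put $\tau=\gamma'(s)$, and
write $\omega,\omega^*$ for $\omega(s),\omega^*(s)$. Let
$$v=\frac{d\omega}{ds}(s)\in V.$$
We will show that $v=0$. Since $\gamma$ is horizontal, (\ref{sum}) gives
\begin{equation}\label{v}
v=e_1\nabla_\tau\omega_1=-e_2\nabla_\tau\omega_2.
\end{equation}

{\em Isotropy.} By (\ref{null}) and b) in the Appendix, the holomorphic
$1$-forms $\langle\omega_i,\nabla\omega_i\rangle_{C_i}$ vanish identically
on $U$. The connection is flat and preserves the intersection form, so taking
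exterior derivatives we obtain
$$\langle\nabla_\xi\omega_i,\nabla_\tau\omega_i\rangle_{C_i}=0
\quad\mbox{for all}\quad\xi\in T_uU.$$
This is the familiar isotropy of the periods of minimal surfaces.
In view of (\ref{sympl}) and (\ref{v}) it can be written as
\begin{equation}\label{iso}
\langle e_1\nabla_\xi\omega_1,v\rangle=\langle e_2\nabla_\xi\omega_2,v\rangle=0,
\quad\xi\in T_uU.
\end{equation}

{\em The choice of $\xi$.} Let $\theta(\tau)$ be the derivative of the period
map in the direction $\tau$, as defined in the Appendix. Transported by $e(u)$,
it becomes an endomorphism $\theta_1\oplus\theta_2$ of $V\oplus V$. We apply
c) and Lemma A of the Appendix to $\HH|_{U'}$, and conclude that
$$\theta_1\oplus\theta_2\in\gg=[\gg,\gg].$$
By Lemma 1, there exists $\xi\in T_uU$ with
$\Omega(\xi)=\theta_1\oplus\theta_2$. Differentiating (\ref{per}) in the
direction $\xi$ we get
$$\theta_1\omega+\theta_2\omega^*+e_1\nabla_\xi\omega_1+e_2\nabla_\xi\omega_2=0.$$
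Together with (\ref{iso}) this gives
\begin{equation}\label{key}
\langle\theta_1\omega+\theta_2\omega^*,\;v\rangle=0.
\end{equation}

{\em Positivity.} Let $v=v'+v''$, where $v'$ is of type $(1,0)$ and $v''$ is of
type $(0,1)$ on $\Sigma_s$. As $s$ is real, $\Sigma_s^*$ is the conjugate of
$\Sigma_s$, so the two types are interchanged on $\Sigma_s^*$. Then (\ref{v})
and the definition of $\theta$ imply that
$$\theta_1\omega=v'',\qquad\theta_2\omega^*=-v'.$$
The class $\Rea\omega(s)=c$ is constant for real $s$. Thus $\overline v=-v$,
that is $v''=-\overline{v'}$. Now (\ref{key}) becomes
$$0=\langle v''-v',\;v'+v''\rangle=-2\langle v',v''\rangle
=2\langle v',\overline{v'}\rangle.$$
But $i\langle v',\overline{v'}\rangle>0$ unless $v'=0$. So $v'=0$, and $v=0$.
This holds for all real $s$ outside a discrete set, and Theorem 3 is proved.
\vspace{.2in}

\noindent
{\bf 3. Closed surfaces associated with a polygon}
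\vspace{.1in}

We turn to Theorem 1. If $\Gamma$ lies in a plane, then so does every minimal
disk bounded by it, by the maximum principle. Such a disk is a holomorphic or
anti-holomorphic map, and by the argument principle it is the Riemann map
onto the interior of $\Gamma$. So {\em we assume from now on that $\Gamma$ does
not lie in a plane.}

Let $A_1,\ldots,A_n$ be the vertices, with subscripts taken modulo $n$, and let
$\ell_j$ be the line through $A_{j-1}$ and $A_j$. We may assume that
$\ell_j\neq\ell_{j+1}$. Denote by $r_j$ the rotation through $\pi$ about
$\ell_j$, and by $R_j$ its linear part. Put
$$\Delta=\{t=(t_1,\ldots,t_n):\;0=t_1<1=t_2<t_3<\ldots<t_{n-1}<t_n=\infty\}.$$
Every minimal disk has a unique parametrization for which the points
$t_j=X^{-1}(A_j)$ form an element of $\Delta$. We call $t$ the {\em position} of
the disk, and the intervals $[t_{j-1},t_j]$ the {\em sides}.

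We use three classical facts, all of which can be found in \cite[Ch.~4]{DHS}.
First, $X$ extends harmonically across the $j$-th open side by the formula
$X(\overline z)=r_jX(z)$ (the Schwarz reflection principle). Second, the area
of $X$ is at most $\mathrm{length}(\Gamma)^2/(4\pi)$. Third, minimal disks of
bounded area which are normalized at three boundary points have equicontinuous
boundary values (the Courant--Lebesgue lemma). The last two facts show that the
points $t_j$ stay apart in the spherical metric. Thus
\begin{equation}\label{compact}
\mbox{\em the positions of all minimal disks lie in a compact subset of }\Delta.
\end{equation}

Let $\widehat G$ be the subgroup of $G(\Gamma)\times\Z_2$ generated by the
elements $\widehat R_j=(R_j,1)$. It is finite, and it acts on $\R^3$ through the
first factor. For $t\in\Delta$, take one copy of $\overline H$ for each
$g\in\widehat G$, and glue the copies $g$ and $g\widehat R_j$ along the $j$-th
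side. On the copies with odd second component we use the conjugate complex
structure. The result is a compact Riemann surface $\Sigma_t$ on which
$\widehat G$ acts. The subgroup $G^+$ of even elements acts holomorphically,
and $\Sigma_t\to\Sigma_t/G^+$ is a Galois covering of the sphere ramified over
the $t_j$. The cell decomposition marks $\Sigma_t$, and $t\mapsto\Sigma_t$ is a
real analytic map to the Teichm\"uller space.

Let $Y:\overline H\to\R^3$ be any continuous map which sends the $j$-th side
into $\ell_j$ for every $j$. Then $Y(t_j)=A_j$. By means of the rotations
$r_j$, the map $Y$ continues to a multivalued function on $\Sigma_t$ whose
branches differ by constants. The branches are single-valued near the points
over $t_j$, because $r_j$ and $r_{j+1}$ both fix $A_j$. The increment of this
function along the $j$-th side of the copy $g$ is $g(A_j-A_{j-1})$. So its
periods define a class
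$$c\in H^1(\Sigma_t,\R^3)$$
which depends only on $\Gamma$. Let $\omega(t)$ be the vector of holomorphic
differentials on $\Sigma_t$ whose real part has class $c$. It depends real
analytically on $t$. We put
$$X_t(z)=A_1+\Rea\int_0^z\omega(t),\quad z\in\overline H,$$
and
$$Z=\{t\in\Delta:\;\omega(t)\cdot\omega(t)=0\}.$$
Then $Z$ is a real analytic subset of $\Delta$. The maps $X_t$ are the
quasi-minimal surfaces of Marx and Shiffman studied in \cite{Heinz}.
\vspace{.1in}

\noindent
{\bf Lemma 2.} {\em (i) For every $t\in\Delta$, the map $X_t$ sends the $j$-th
side into $\ell_j$, and its harmonic continuation across this side is
$r_jX_t(\overline z)$.

(ii) If $X$ is a minimal disk with position $t$, then $t\in Z$ and $X=X_t$.

(iii) For every $t\in\Delta$, the vector $\omega(t)$ is not a constant vector
times a scalar differential. In particular, the genus of $\Sigma_t$ is at least
two.}
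\vspace{.1in}

{\em Proof.} Take any $Y$ as above. The harmonic function $\Rea\int\omega(t)$
has the form $Y+y$, where $y:\Sigma_t\to\R^3$ is single-valued. The branches of
$g^{-1}Y\circ g$ differ from those of $Y$ by constants, so $Y+g^{-1}y\circ g$ is
harmonic for every $g\in\widehat G$. Hence $g^{-1}y\circ g-y$ is harmonic on
$\Sigma_t$, and so is constant. Averaging over $\widehat G$, we change $y$ by a
constant and achieve that $y\circ g=gy$. On the $j$-th side we then have
$y=R_jy$, so $y$ is parallel to $\ell_j$ there, and $y(t_j)=0$. It follows that
$X_t=Y+y$, and (i) holds.

To prove (ii), take $Y=X$. By the reflection principle its continuation is
harmonic on $\Sigma_t$ away from the points over the $t_j$. It is continuous at
these points, so they are removable. A harmonic differential is determined by
its periods, so $X=X_t$. Since $X$ is conformal, $\omega(t)$ is null.

If (iii) failed, the image of $X_t$ would lie in a plane. But by (i) it
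contains all vertices of $\Gamma$. This proves the lemma.
\vspace{.2in}

\noindent
{\bf 4. Variation of slits. Proof of Theorem 1}
\vspace{.1in}

We do not claim that $Z$ is discrete. Suppose that the line of some edge
continues beyond a vertex inside a minimal disk. We can slit the disk along
this line and vary the length of the slit, just as for the circular polygons in
\cite{EG}. This gives a curve in $Z$. Along it the surface does not move, but its
boundary is no longer a Jordan curve. We now show that the surface does not
move along {\em any} curve in $Z$.

Let $s\mapsto t(s)$ be a real analytic arc in $Z$. By Theorem 3, all periods of
$\omega(t(s))$ are constant. Let $F(z,s)$ be a primitive of $\omega(t(s))$
which is analytic in $s$ and satisfies $\Rea F(\cdot,s)=X_{t(s)}$ on
$\overline H$. It is defined up to a purely imaginary vector depending on $s$.
\vspace{.1in}

\noindent
{\bf Lemma 3.} {\em This vector can be chosen so that $F_s$ and $F_z$ are
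everywhere linearly dependent.}
\vspace{.1in}

{\em Proof.} Analytic continuation along a loop $\delta$ in the sphere punctured
at the $t_j$ transforms $F$ to $R_\delta F+b_\delta(s)$, where $R_\delta\in G^+$
does not depend on $s$. By Lemma 2(i), $\Rea b_\delta$ does not depend on $s$
either. If $R_\delta=I$, then $\delta$ lifts to a closed curve on
$\Sigma_{t(s)}$, and $b_\delta$ is a period of $\omega(t(s))$, so it is constant.
Therefore $db_\delta/ds$ depends only on $R_\delta$, and defines a purely
imaginary cocycle of the finite group $G^+$. If $a(s)$ is the average of this
cocycle over $G^+$, then
$$\frac{db_\delta}{ds}=a-R_\delta a.$$
We subtract $\int a\,ds$ from $F$. After this all $b_\delta$ are constant, so
the continuation along $\delta$ multiplies both $F_s$ and $F_z$ by the orthogonal
matrix $R_\delta$. Thus, for fixed $s$,
$$\varphi=(F_s\cdot F_z)\,dz$$
is a single-valued holomorphic differential on the punctured sphere.

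Near a finite point $t_j$, we have $F(z,s)=\widetilde F(\zeta,s)$, where
$\widetilde F$ is analytic, $\zeta=(z-t_j(s))^{1/m}$, and $m$ is the order of
ramification. So
$$F_s=\widetilde F_s-t_j'(s)F_z.$$
Since $F_z\cdot F_z=0$, we obtain
$F_s\cdot F_z=\widetilde F_s\cdot F_z=O(|z-t_j|^{1/m-1})$. Hence the
singularity of $\varphi$ at $t_j$ is removable. The same argument applies at
$\infty$, in the coordinate $1/z$. There are no non-zero holomorphic
differentials on the sphere, so
$$F_s\cdot F_z=0.$$
Differentiating $F_z\cdot F_z=0$ we get $F_{zs}\cdot F_z=0$ and
$F_{zz}\cdot F_z=0$. Differentiating $F_s\cdot F_z=0$ with respect to $z$, we
then get $F_s\cdot F_{zz}=0$. So both $F_s$ and $F_z$ are orthogonal to $F_z$ and
$F_{zz}$. By Lemma 2(iii), the vectors $F_z$ and $F_{zz}$ are independent for
generic $z$, so their orthogonal complement in $\C^3$ is a line. This proves the
lemma.
\vspace{.1in}

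Let $\mathcal{S}$ be the set of all germs of irreducible analytic curves in
$\C^3$. The normalizations of these germs serve as charts, and make each
connected component of $\mathcal{S}$ a Riemann surface (an analytic
configuration in the sense of Weierstrass). Sending a germ to its center gives a
holomorphic map $\iota:\mathcal{S}\to\C^3$. By the maximum principle, no
component of $\mathcal{S}$ is compact. Every non-constant holomorphic map from a
Riemann surface to $\C^3$ lifts to a holomorphic map to $\mathcal{S}$.

The function $F(\cdot,s)$ of Lemma 3 is holomorphic on $\Sigma_{t(s)}$ near each
point of $\overline H$. So we have continuous maps
$$h_s:\overline H\to\mathcal{S},\qquad\iota\circ h_s=F(\cdot,s),$$
which are holomorphic in $H$.
\vspace{.1in}

\noindent
{\bf Lemma 4.} {\em The map $(z,s)\mapsto h_s(z)$ is continuous.}
\vspace{.1in}

{\em Proof.} Take a local coordinate $\zeta$ on $\Sigma_{t(s)}$ depending
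analytically on $s$, and extend $F$ to complex $s$. By Lemma 3 we obtain a
non-constant holomorphic map $(\zeta,s)\mapsto F$ of rank at most one. All its
fibers have pure dimension one. By Remmert's rank theorem
\cite[Ch.~V]{Loj}, it maps a suitable small neighborhood of a given point onto an
analytic curve. As the source is smooth, the image of its germ is an irreducible
germ of a curve, and the map lifts holomorphically to the normalization of this
germ. The lift is $h_s(\zeta)$. This proves the lemma.
\vspace{.1in}

In particular, all $h_s$ take values in one component $\mathcal{S}_0$ of
$\mathcal{S}$. The next lemma is a version of the theorem on the absence of
false branch points \cite{GOR}.
\vspace{.1in}

\noindent
{\bf Lemma 5.} {\em If $X_{t(s)}$ is a minimal disk bounded by $\Gamma$, then
$h_s(\partial H)$ is a Jordan curve which divides $\mathcal{S}_0$ into two
regions, and $h_s$ maps $H$ conformally onto one of them.}
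\vspace{.1in}

{\em Proof.} The map $\Rea\iota\circ h_s=X_{t(s)}$ is injective on $\partial H$,
so $J=h_s(\partial H)$ is a Jordan curve. Its complement has at most two
components. On each of them the number $\nu$ of preimages of a point in $H$,
counted with multiplicity, is constant. When we cross $J$ at a generic point,
$\nu$ changes by exactly one. So there are two components. Since
$\mathcal{S}_0$ is not compact, $\nu=0$ on one of them, and then $\nu=1$ on the
other. As $h_s$ is open on $H$, its image cannot meet $J$. This proves the lemma.
\vspace{.1in}

{\em Proof of Theorem 1.} The analytic set $Z$ has a locally finite partition
into connected real analytic submanifolds \cite{BM}. By (\ref{compact}), the
positions of all minimal disks lie in finitely many of these strata. So it is
enough to prove that two minimal disks whose positions belong to the same
stratum coincide.

Join the two positions by a piecewise analytic path $t(s)$, $0\leq s\leq 1$, in
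this stratum. We apply Lemma 3 to its pieces one after another, choosing the
constants of integration so that $F$ is continuous in $s$. By Lemma~4 we obtain
a homotopy $h_s:\overline H\to\mathcal{S}_0$.

Let $L\subset\mathcal{S}_0$ be the set of points which $\Rea\iota$ maps to
$\ell_1\cup\ldots\cup\ell_n$. It is closed. It is nowhere dense, because
$\Rea\iota$ is a non-constant conformal harmonic map on $\mathcal{S}_0$, and so
is an immersion outside a discrete set. By Lemma 2(i),
$h_s(\partial H)\subset L$ for all $s$. Therefore the number of preimages of a
point of $\mathcal{S}_0\setminus L$ under $h_s$, counted with multiplicity, does
not depend on $s$.

It follows that $h_0(H)$ and $h_1(H)$ agree outside $L$, so they have the same
closure. By Lemma 5, each of them is the interior of its closure. Thus
$h_0(H)=h_1(H)$, and $h_1^{-1}\circ h_0$ is a conformal automorphism of $H$ which
transforms one minimal disk to the other. This completes the proof.
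\vspace{.2in}

\noindent
{\bf 5. Triply periodic surfaces. Proof of Theorem 2}
\vspace{.1in}

On a surface of higher genus the differential $\varphi$ of Lemma 3 need not
vanish. We use embeddedness instead.

We need the following compactness theorem \cite{CS,White}. In a closed
Riemannian $3$-manifold, every sequence of closed connected embedded minimal
surfaces of bounded genus and area has a subsequence which converges, as
varifolds and in the Hausdorff sense, to a closed connected embedded minimal
surface with some integer multiplicity. If the multiplicity is one, the
convergence is smooth. Otherwise the limit, or its two-sided double cover, is
stable.

In the flat torus $T$ a stable surface is totally geodesic, as one sees by
substituting the function $1$ into the second variation. So in the second case
the surfaces of the sequence eventually lie in a product neighborhood of a flat
$2$-torus. The height function is harmonic on them, hence constant, and they are
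flat tori. This is impossible for $g\geq2$. Therefore {\em the set of surfaces
in Theorem 2 is compact in the smooth topology.}

Let $\mathcal{M}'$ be the space of pairs $(C,c)$, where $C\in\mathcal{M}$ is a
curve of genus $g$ with a level $3$ structure, and $c\in H^1(C,\Lambda)$. It is a
covering space of $\mathcal{M}$. Each pair determines a vector $\omega$ of
holomorphic differentials whose real part has class $c$, and a harmonic map
$\Rea\int\omega:C\to T$, defined up to translation. Let
$Z'\subset\mathcal{M}'$ be the real analytic set where $\omega$ is null. Let
$W\subset Z'$ be the subset where the map is an embedding of area at most $A$.
We have just seen that $W$ is compact, and we have to prove that it is finite.

Nearby points of a real analytic set can be joined within this set by short
piecewise analytic paths \cite{BM}. So by Theorem 3, the class of $\omega$ is
locally constant on $Z'$, with respect to a local marking. The area is
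determined by this class, so it is locally constant too. To be an embedding is
an open condition. Thus $W$ is open in $Z'$.

Fix a point of $W$, and let $\omega_0$ be the class of $\omega$ at this point.
We have shown that near this point $W$ is defined by the conditions
$$\omega_0\in H^{1,0}(C)^3,\qquad\omega_0\cdot\omega_0=0.$$
These conditions are holomorphic in $C$. So $W$ is a compact {\em complex}
analytic subset of $\mathcal{M}'$.

Suppose that $W$ is infinite. Its projection to $\mathcal{M}$ has finite fibers,
and the image is a compact analytic subset of a quasi-projective variety. So
the image is a projective variety of positive dimension, and contains a compact
curve. Normalizing a one-dimensional component of the preimage of this curve in
$W$, we obtain a compact Riemann surface $B$ and a holomorphic map $B\to W$ whose
projection to $\mathcal{M}$ is not constant.

Let $S\to B$ be the corresponding family of curves, and $K_{S/B}$ its relative
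canonical bundle. The three components of $\omega$ are holomorphic sections of
$K_{S/B}$. They have no common zeros, since all our surfaces are immersed. They
define a holomorphic map $S\to\mathbf{P}^2$ under which $\mathcal{O}(1)$ pulls
back to $K_{S/B}$. As $\omega$ is null, the image of this map lies in a conic.
Therefore
$$K_{S/B}^2=0.$$
But by a theorem of Arakelov \cite{Ar}, $K_{S/B}^2>0$ for every non-isotrivial
family of smooth curves of genus $g\geq2$ over a compact curve. This
contradiction proves Theorem 2.
\vspace{.2in}

\noindent
{\bf 6. Remarks and a conjecture}
\vspace{.1in}

1. Theorem 3 holds in every dimension $k$, but it does not say that the family
is trivial. Holomorphic curves in an abelian variety can move, and so can the
branch points of a ramified covering of a fixed minimal surface. In both cases
all periods stay constant, in agreement with the theorem.
\vspace{.1in}

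2. For an arbitrary polygon the surface $\Sigma_t$ is not compact. Its
cohomology has to be replaced by the cohomology of the punctured sphere with
coefficients in the orthogonal local system defined by the $R_j$. The argument
of Lemma 3, the isotropy and the positivity do not depend in an essential way on
the finiteness of $G(\Gamma)$. The theorems of Deligne do. When $G(\Gamma)$ is
finite, the isomonodromic deformation of (\ref{ode}) is algebraic, and the
periods satisfy a linear differential equation on an algebraic variety. In
general the coefficients of this linear equation are transcendental solutions of
a Garnier system, and we do not have a substitute for Lemma A. We conjecture
that the conclusion of Theorem 1 holds for all polygons.
\vspace{.2in}

\noindent
{\bf Appendix. Facts from Hodge theory}
\vspace{.1in}

Let $U$ be a smooth connected quasi-projective variety. Consider finitely many
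smooth projective families of curves over $U$, possibly with repetitions, and
let $\HH$ be the direct sum of their first cohomology bundles. It carries the
Gauss--Manin connection $\nabla$ and the decomposition
$\HH=\HH^{1,0}\oplus\HH^{0,1}$.

For a holomorphic tangent vector $\xi\in T_uU$, we define
$\theta(\xi)\in\End\HH_u$ as follows. It is zero on $\HH^{0,1}_u$. It sends
$\omega\in\HH_u^{1,0}$ to the $(0,1)$-component of $\nabla_\xi\omega$, where
$\omega$ is extended in any way to a local holomorphic section of $\HH^{1,0}$.
This is the derivative of the period map. On a tensor bundle
$\HH^{\otimes a}\otimes(\HH^*)^{\otimes b}$, the operator $\theta(\xi)$ acts as a
derivation, and sends a section of type $(p,q)$ to the $(p-1,q+1)$-component of
its covariant derivative along $\xi$.

We use the following known results.
\vspace{.1in}

a) The bundles $\HH$ and $\HH^{1,0}$, the intersection form and the connection
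$\nabla$ are algebraic, with respect to the algebraic structure of de Rham
cohomology \cite{KO}.
\vspace{.05in}

b) Let $\omega$ be a holomorphic differential on the curves $C$ of one family
which depends holomorphically on the parameter, and let $\mu$ be a Beltrami
differential representing $\xi$. Then
$$\int_C\omega\wedge\nabla_\xi\omega=\mathrm{const}\int_C\mu\,\omega^2,$$
with an absolute constant. This is Rauch's variational formula \cite{Rauch}.
\vspace{.05in}

c) The identity component of the Zariski closure of the monodromy group of
$\HH$ is semisimple \cite[4.2.9]{Del}.
\vspace{.05in}

d) The Hodge components of a flat global section of a tensor bundle of $\HH$
are flat. This is the theorem of the fixed part \cite[4.1.2]{Del}, applied to
fiber products of our families.
\vspace{.1in}

The following consequence is standard.
\vspace{.1in}

\noindent
{\bf Lemma A.} {\em For every $\xi\in T_uU$, the endomorphism $\theta(\xi)$
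belongs to the monodromy algebra $\gg$ at $u$.}
\vspace{.1in}

{\em Proof.} Passing to a finite unramified covering of $U$, we may assume that
the Zariski closure of the monodromy group is connected. It is semisimple by c).
A reductive subgroup of $GL(\HH_u)$ is the stabilizer of its invariant tensors
\cite[Proposition 3.1]{Del2}. So it is enough to show that $\theta(\xi)$
annihilates every invariant tensor. Such a tensor extends to a flat global
section, and by d) each Hodge component $\sigma$ of this section is flat.
As $\theta(\xi)\sigma$ is a component of $\nabla_\xi\sigma=0$, it vanishes. This
proves the lemma.

\begin{thebibliography}{99}
\bibitem{Ar} S. Arakelov, Families of algebraic curves with fixed degeneracies,
Math. USSR Izv. 5 (1971), 1277--1302.
\bibitem{Ax} J. Ax, On Schanuel's conjectures, Ann. of Math. 93 (1971), 252--268.
\bibitem{BaT} B. Bakker and J. Tsimerman, The Ax--Schanuel conjecture for
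variations of Hodge structures, Invent. Math. 217 (2019), 77--94.
\bibitem{BM} E. Bierstone and P. Milman, Semianalytic and subanalytic sets,
Publ. Math. IH\'ES 67 (1988), 5--42.
\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo,
A differential approach to Ax--Schanuel, I, arXiv:2102.03384.
\bibitem{BT} R. B\"ohme and A. Tromba, The index theorem for classical minimal
surfaces, Ann. of Math. 113 (1981), 447--499.
\bibitem{Borel} A. Borel, Linear algebraic groups, 2nd ed., Springer, 1991.
\bibitem{CS} H. I. Choi and R. Schoen, The space of minimal embeddings of a
surface into a three-dimensional manifold of positive Ricci curvature,
Invent. Math. 81 (1985), 387--394.
\bibitem{Del} P. Deligne, Th\'eorie de Hodge, II, Publ. Math. IH\'ES 40 (1971),
5--57.
\bibitem{Del2} P. Deligne, Hodge cycles on abelian varieties, in: Lecture Notes
in Math. 900, Springer, 1982.
\bibitem{Des} L. Desideri, Probl\`eme de Plateau, \'equations fuchsiennes et
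probl\`eme de Riemann--Hilbert, M\'em. Soc. Math. France 133 (2013).
\bibitem{DHS} U. Dierkes, S. Hildebrandt and F. Sauvigny, Minimal surfaces,
2nd ed., Springer, 2010.
\bibitem{E} A. Eremenko, Metrics of constant positive curvature with conic
singularities. A survey, arXiv:2103.13364.
\bibitem{EG} A. Eremenko and A. Gabrielov, Circular pentagons and real
solutions of Painlev\'e VI equations, arXiv:1611.01356.
\bibitem{Gar} R. Garnier, Le probl\`eme de Plateau, Ann. Sci. \'Ecole Norm.
Sup. 45 (1928), 53--144.
\bibitem{GOR} R. Gulliver, R. Osserman and H. Royden, A theory of branched
immersions of surfaces, Amer. J. Math. 95 (1973), 750--812.
\bibitem{Heinz} E. Heinz, Zum Marx--Shiffmanschen Variationsproblem,
J. Reine Angew. Math. 344 (1983), 196--200.
\bibitem{Jakob} R. Jakob, Finiteness of the set of solutions of Plateau's
problem for polygonal boundary curves, Ann. Inst. H. Poincar\'e Anal. Non
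Lin\'eaire 24 (2007), 963--987.
\bibitem{KO} N. Katz and T. Oda, On the differentiation of de Rham cohomology
classes with respect to parameters, J. Math. Kyoto Univ. 8 (1968), 199--213.
\bibitem{KPS} M. Koiso, P. Piccione and T. Shoda, On bifurcation and local
rigidity of triply periodic minimal surfaces in $\R^3$, Ann. Inst. Fourier 68
(2018), 2743--2778.
\bibitem{Loj} S. \L ojasiewicz, Introduction to complex analytic geometry,
Birkh\"auser, 1991.
\bibitem{Meeks} W. H. Meeks III, The theory of triply periodic minimal surfaces,
Indiana Univ. Math. J. 39 (1990), 877--936.
\bibitem{Nit} J. C. C. Nitsche, Contours bounding at most finitely many
solutions of Plateau's problem, in: Complex analysis and its applications,
Nauka, Moscow, 1978.
\bibitem{Rauch} H. Rauch, On the transcendental moduli of algebraic Riemann
surfaces, Proc. Nat. Acad. Sci. USA 41 (1955), 42--49.
\bibitem{Tan} S. Tan, Finiteness of Fuchsian equations with unitarizable
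monodromy on compact Riemann surfaces, arXiv:2610.17116.
\bibitem{Tomi} F. Tomi, On the local uniqueness of the problem of least area,
Arch. Rational Mech. Anal. 52 (1973), 312--318.
\bibitem{White} B. White, On the compactness theorem for embedded minimal
surfaces in 3-manifolds with locally bounded area and genus,
Comm. Anal. Geom. 26 (2018), 659--678.
\end{thebibliography}
\end{document}
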